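\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\allowdisplaybreaks \numberwithin{equation}{section}

\title{Anomalous Dissipation in a Steady Gaussian Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

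\begin{document}

\begin{abstract}
We consider a passive scalar carried by the time-independent, incompressible
Gaussian flow with a power law spectrum and H\"older exponent $\alpha$ on the
torus of dimension $d\ge3$. We prove that for every $0<\alpha<1/2$, and so in
particular for the Kolmogorov exponent $1/3$, the dissipation of the scalar
does not vanish with the diffusivity. Each non-constant initial datum is almost
surely dissipated anomalously on every time interval, and on average it loses a
fraction of its variance that does not depend on the datum. We also find the
time scale $|k|^{-(1-2\alpha)}$ on which the wave number $k$ is dissipated, and
show that two particles released at one point separate like $t^{1/(1-2\alpha)}$
in the limit of zero diffusivity. The proofs rest on a diffusion approximation
for a pair of particles swept through the small scales of the field, which is
applied at every scale between the dissipative and the macroscopic one.
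\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a steady divergence free vector field on the torus
$\T^d=\R^d/\Z^d$. This paper concerns the passive scalar equation
\begin{equation}\label{maineq}
\phi^\kappa_t+u\cdot\nabla\phi^\kappa-\kappa\Delta\phi^\kappa=0,
\qquad \phi^\kappa(x,0)=\phi_0(x),
\end{equation}
with a small diffusivity $\kappa$. After a change of time, this is the equation
with unit diffusivity and a flow of large amplitude $A=1/\kappa$. The solution
relaxes to the average $\overline\phi$ of $\phi_0$, and the energy it has lost
by time $t$ is
\begin{equation}\label{loss}
\cD^\kappa_t(\phi_0)=\|\phi_0\|^2-\|\phi^\kappa(t)\|^2
=2\kappa\int_0^t\|\nabla\phi^\kappa(t')\|^2\,dt',
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\T^d)$. We ask whether a typical flow can
make this loss occur on the time scale of the flow itself, however small
$\kappa$ is.

Without a flow, relaxation takes a time of order $1/\kappa$. Constantin,
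Kiselev, Ryzhik and Zlato\v s \cite{CKRZ} proved that a Lipschitz flow reduces
this time to $o(1/\kappa)$ exactly when $u\cdot\nabla$ has no non-constant
eigenfunction in $H^1$. Rates were later deduced from mixing estimates
\cite{CDE,FI}. A Lipschitz flow cannot do better than $|\log\kappa|$
\cite{Seis}, and this time is attained in \cite{BBP,ELM}; see also \cite{JZ} for
a smooth steady exponential mixer on $\T^3$. Turbulent flows are expected to do
better still. They are only H\"older continuous in the limit, and the theory of
scalar turbulence starts from the premise that \eqref{loss} stays positive as
$\kappa\to0$.

This premise has been verified in two settings. One is Kraichnan's model
\cite{Kr68}, where the velocity is Gaussian and white in time, so that the
two-point function solves a closed equation \cite{BGK,LR,Rowan}. The other
consists of velocity fields constructed for the purpose
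\cite{DEIJ,CCS,AV,BSW,HR}, including steady ones \cite{JS}. Neither covers the
standard model of synthetic turbulence, a Gaussian field with a power law
spectrum that is frozen in time; frozen Gaussian fields were already simulated
in \cite{Kr70}. Such a field has no closed moment equations, no separation of
scales, and no adjustable geometry.

The physical literature has a clear prediction for this model
\cite{CGHKV,TD,EB}. The large eddies sweep particles through the small ones,
which therefore act almost as a white noise. For the Kolmogorov spectrum and a
strong mean flow, Thomson and Devenish \cite{TD} concluded that the squared
distance between two particles grows like $t^6$ instead of Richardson's $t^3$.
On the rigorous side, Kesten and Papanicolaou \cite{KP} proved a diffusion limit
for a particle in a weak smooth random field with a mean flow (see also
\cite{KR}), and Fannjiang \cite{Fa} obtained Kraichnan's model as a limit of
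fields whose correlation time tends to zero. In these results the velocity field
changes along the limit. For a fixed steady random H\"older field, the closest
works we know are those of Colombo, Hess-Childs and Rowan \cite{CHR}, on the
regularity threshold for uniqueness of trajectories, and of Bagnara, Boutros,
De Lellis and Mayboroda \cite{BBDM}, who rule out anomalous dissipation in two
dimensions and for certain fields of special structure in higher dimensions.

We now specify the flow. Let $P_k$ be the orthogonal projection onto $k^\perp$,
with $P_0=I$. Fix $U\in\R^d$, possibly zero, and let $u=U+w$, where $w$ is the
centered Gaussian vector field with covariance
\begin{equation}\label{field}
\E\,w(x)\otimes w(y)=\sum_{k\in2\pi\Z^d\setminus\{0\}}
|k|^{-d-2\alpha}P_k\,e^{ik\cdot(x-y)}.
\end{equation}
Almost surely $u$ is divergence free and H\"older continuous with every exponent
less than $\alpha$. The value $\alpha=1/3$ gives the energy spectrum
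$|k|^{-5/3}$. Throughout the paper
\[
d\ge3,\qquad 0<\alpha<\tfrac12,\qquad \gamma=1-2\alpha .
\]

\begin{definition}
A flow dissipates the datum $\phi_0$ anomalously if
$\limsup_{\kappa\to0}\cD^\kappa_t(\phi_0)>0$ for every $t>0$.
\end{definition}

\begin{theorem}\label{main}
Let $u$ be the Gaussian flow above, and let $t>0$.
\begin{itemize}
\item[(i)] There is $c>0$ such that for all $\phi_0\in L^2(\T^d)$,
\[
\liminf_{\kappa\to0}\E\,\cD^\kappa_t(\phi_0)\ge c\,\|\phi_0-\overline\phi\|^2 .
\]
\item[(ii)] For every non-constant $\phi_0\in L^2(\T^d)$,
\begin{equation}\label{inprob}
\lim_{\eps\to0}\limsup_{\kappa\to0}\Pp\big(\cD^\kappa_t(\phi_0)\le\eps\big)=0 .
\end{equation}
In particular, $u$ almost surely dissipates $\phi_0$ anomalously.
\end{itemize}
\end{theorem}

\noindent{\it Remarks.} 1. To our knowledge, this is the first proof of
anomalous dissipation for a Gaussian velocity field with a power law spectrum
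that is not white in time. In terms of the amplitude $A$, a definite part of
the relaxation takes place by time $t/A$, which no Lipschitz flow can achieve.

2. The exceptional null set in (ii) may depend on $\phi_0$. We do not prove an
almost sure bound on the norm of the solution operator, and we do not treat
$\alpha\ge1/2$.
\smallskip

Theorem~\ref{main} will be deduced from a sharp description of the time it takes
to dissipate a single mode. Let $S^\kappa_t$ be the solution operator of
\eqref{maineq}, let $e_k(x)=e^{ik\cdot x}$, and put
$a^\kappa_k(t)=\E\|S^\kappa_te_k\|^2$. This is a non-increasing function of $t$.

\begin{theorem}\label{modes}
For every $\eps>0$ there is $K$ such that for all $k\in2\pi\Z^d$ with $|k|\ge K$,
\[
\liminf_{\kappa\to0}a_k^\kappa\big(K^{-1}|k|^{-\gamma}\big)\ge1-\eps,
\qquad
\limsup_{\kappa\to0}a_k^\kappa\big(K|k|^{-\gamma}\big)\le\eps .
\]
\end{theorem}

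The cause of the dissipation is explosive separation of particles. Let $B,B'$ be
independent Brownian motions, independent of $u$, and let
\begin{equation}\label{sde}
dX=u(X)\,dt+\sqrt{2\kappa}\,dB,\qquad dY=u(Y)\,dt+\sqrt{2\kappa}\,dB',
\qquad X_0=Y_0=0 .
\end{equation}

\begin{theorem}\label{pairs}
For every $\eps>0$ there are $K$ and $t_0>0$ such that for $0<t\le t_0$,
\[
\liminf_{\kappa\to0}\Pp\big(K^{-1}t^{1/\gamma}\le\dist(X_t,Y_t)\le
Kt^{1/\gamma}\big)\ge1-\eps .
\]
\end{theorem}

For $\alpha=1/3$ this is the $t^6$ law of \cite{TD}, for the typical squared
distance at short times. It holds with or without a mean flow.

\begin{corollary}\label{nonunique}
Almost surely, for almost every $x\in\T^d$ and every $t>0$, the equation
$\dot X=u(X)$, $X_0=x$, has more than one solution on $[0,t]$.
\end{corollary}

Here is the idea of the proof. Suppose that two particles are a distance $s$
apart and move with a velocity close to $V\ne0$. Eddies of size $s$ have
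strength $s^\alpha$ and are crossed in time $s/|V|$. They give the pair a
relative diffusivity of order $s^{1+2\alpha}$, which changes the distance in
time $s^\gamma$. In Section~\ref{approx} we prove this as a diffusion
approximation that holds conditionally on the past of the pair. Following
\cite{KP}, we compare the paths with paths that do not depend on the part of the
field just ahead. The new difficulty is that infinitely many scales act at once.

The limiting diffusion is degenerate: it does not move a pair in which one
particle trails the other along the flow. But the field is steady, so we may
stop the leader and let the other particle catch up. In Section~\ref{separation}
we repeat this at every step, and obtain a submartingale that carries the pair
from the dissipative scale to a macroscopic one. The theorems are proved in
Section~\ref{dissipation}.

\section{Preliminaries}\label{prelim}

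We fix a small $\zeta>0$, depending only on $\alpha$. The field $-u$ is of the
same form as $u$, with $-U$ in place of $U$. We may therefore change the sign and
assume that $S^\kappa_t$ is the Markov semigroup of \eqref{sde}.

We first split the field into independent pieces with finite range of
dependence, by a standard device (compare \cite{HS}). Take a real radial
function $\psi\in C_c^\infty(\{|x|<1/2\})$, normalized by
$\int_0^\infty\rho^{d+2\alpha+1}\hat\psi(\rho)^2\,d\rho=1$. Define a matrix
function $Q$ on $\R^d$ by
\[
\hat Q(k)=|k|^2P_k\int_{1/2}^1\rho^{d+2\alpha+1}\hat\psi(\rho|k|)^2\,d\rho ,
\]
and let $Q_r(x)=r^{2\alpha}Q(x/r)$ for $r\in2^{\Z}$. Since $|k|^2P_k$ is a
polynomial, $Q_r$ is smooth and supported in $\{|x|<r\}$. It is also even,
symmetric and divergence free, and
\begin{equation}\label{sumQ}
\sum_{r\in2^\Z}\hat Q_r(k)=|k|^{-d-2\alpha}P_k .
\end{equation}
Thus we may write
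\[
u=v+\sum_{r\le1/4}w_r ,
\]
with independent, smooth, stationary, divergence free Gaussian summands. The
covariance of the {\it layer} $w_r$ is the periodization of $Q_r$, and $v$
contains $U$ and the scales $r>1/4$. On the ball $\Omega=\{|x|<1/4\}$ the
covariance of $w_r$ is exactly $Q_r(x-y)$. The antisymmetric matrix
$H_r^{ij}=\Delta^{-1}(\partial_jw_r^i-\partial_iw_r^j)$ satisfies
$\partial_jH_r^{ij}=w_r^i$. Put
\[
N=\|v\|_{C^1}+\sup_{r\le1/4}r^{\zeta-\alpha}
\Big(r^{-1}\|H_r\|_\infty+\sum_{j=0}^2r^j\|\nabla^jw_r\|_\infty\Big).
\]

\begin{lemma}\label{N}
We have $\E e^N<\infty$. If $g$ is any sum of distinct layers, with or without
$v$, then $|g|\le CN$ and $|g(x)-g(y)|\le CN|x-y|^{\alpha-\zeta}$.
\end{lemma}

\begin{proof}
The variances of $\nabla^jw_r$ and of $r^{-1}\nabla^jH_r$ are
$O(r^{2\alpha-2j})$. Apply the Sobolev inequality on each of $r^{-d}$ cubes of
side $r$. It follows that the $p$-th moment of the term with index $r$ in the
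supremum is $O(r^{p\zeta-d})$. Taking $p>d/\zeta$ shows that $N$ is finite
almost surely, and Fernique's theorem gives $\E e^N<\infty$. The other claims
follow by summing over $r$.
\end{proof}

The finest layers have no effect on the scalar. Let $b=2/(2+\alpha)$, let
$\tilde u$ be obtained from $u$ by deleting the layers with $r<\kappa^b$, and let
$\tilde S^\kappa_t$ be the corresponding semigroup.

\begin{lemma}\label{trunc}
As $\kappa\to0$, we have
$\E\sup_t\|S^\kappa_t-\tilde S^\kappa_t\|_{L^2\to L^2}\to0$.
\end{lemma}

\begin{proof}
Let $H=\sum_{r<\kappa^b}H_r$, $\tilde\phi=\tilde S^\kappa_t\phi_0$ and
$\theta=S^\kappa_t\phi_0-\tilde\phi$. Integrating by parts and using the
antisymmetry of $H$, we get
\[
\frac12\frac d{dt}\|\theta\|^2\le-\kappa\|\nabla\theta\|^2
+\|H\|_\infty\|\nabla\tilde\phi\|\|\nabla\theta\|
\le\frac{\|H\|_\infty^2}{4\kappa}\|\nabla\tilde\phi\|^2 .
\]
By \eqref{loss}, $\|\theta(t)\|\le\|H\|_\infty\|\phi_0\|/(2\kappa)$. Finally,
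$\|H\|_\infty\le CN\kappa^{b(1+\alpha-\zeta)}$, and $b(1+\alpha-\zeta)>1$.
\end{proof}

The first identity in the next lemma is the fluctuation-dissipation relation
used in \cite{BGK,DE}.

\begin{lemma}\label{two}
Let $X^x,Y^x$ solve \eqref{sde} with the common starting point $x$, and let
$\E_B$ denote the expectation over $B,B'$. Then
\begin{equation}\label{fdr}
\cD^\kappa_t(\phi_0)=\frac12\int_{\T^d}\E_B|\phi_0(X^x_t)-\phi_0(Y^x_t)|^2\,dx .
\end{equation}
Moreover,
\begin{equation}\label{diag}
\E\|S^\kappa_t\phi_0\|^2=\sum_ka^\kappa_k(t)|\hat\phi_0(k)|^2,
\qquad a_k^\kappa(t)=\E\,e^{ik\cdot(X_t-Y_t)} .
\end{equation}
The same holds for $\tilde u$.
\end{lemma}

\begin{proof}
We have $|S^\kappa_t\phi_0(x)|^2=\E_B\,\phi_0(X^x_t)\overline{\phi_0(Y^x_t)}$,
and the diffusion preserves Lebesgue measure. This gives \eqref{fdr}. By
stationarity, the joint law of $(X^x_t-x,Y^x_t-x)$ does not depend on $x$, which
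gives \eqref{diag}.
\end{proof}

The relative diffusivity of a pair swept with velocity $V\neq0$ will be
\begin{equation}\label{Ddef}
D_V(z)=\sum_{r\in2^\Z}\int_\R\big[Q_r(tV)-Q_r(z+tV)\big]\,dt .
\end{equation}
Each integral is an even function of $z$, so the term with index $r$ is bounded
by
\begin{equation}\label{Dterm}
C|V|^{-1}r^{1+2\alpha}\min(1,|z|^2/r^2).
\end{equation}
The series converges because $\alpha<1/2$.

\begin{lemma}\label{D}
Let $y=P_Vz$, $\hat y=y/|y|$ and $\hat V=V/|V|$. There are $b_1,b_2>0$ such that
\[
D_V(z)=\frac{|y|^{1+2\alpha}}{|V|}\Big[b_1\hat V\otimes\hat V
+b_2\big((d-1+2\alpha)P_V-(1+2\alpha)\hat y\otimes\hat y\big)\Big].
\]
In particular, $D_V(z)$ is smooth and positive definite for $y\ne0$, and it is
locally Lipschitz in $(V,z)$. For a function $g(|y|)$,
\begin{equation}\label{radial}
D_V:\nabla^2g=b_2(d-2)\frac{|y|^{1+2\alpha}}{|V|}
\Big(g''+\frac{d-1+2\alpha}{|y|}\,g'\Big).
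\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sumQ},
\[
D_V(z)=\frac{(2\pi)^{1-d}}{|V|}\int_{V^\perp}|k|^{-d-2\alpha}P_k\,
(1-\cos k\cdot y)\,dk .
\]
This matrix is homogeneous of degree $1+2\alpha$ in $y$ and has $V$ as an
eigenvector, with a positive eigenvalue. Its block on $V^\perp$ is covariant
under the orthogonal group of $V^\perp$, so it has the form
$|y|^{1+2\alpha}(c_1P_V+c_2\hat y\otimes\hat y)$. The block is divergence free,
which means that $(1+2\alpha)c_1+(d-1+2\alpha)c_2=0$. Its trace is positive
because $d\ge3$. This proves the formula, and \eqref{radial} follows from it.
\end{proof}

The block on $V^\perp$ is the pair diffusivity of Kraichnan's model in dimension
$d-1$ with exponent $1+2\alpha$. The radial test functions used in
Section~\ref{separation} are familiar from that model \cite{BGK,LR}.

\section{The Diffusion Approximation}\label{approx}

In this section and the next, $u$ denotes the truncated field $\tilde u$, viewed
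as a smooth periodic field on $\R^d$. All layers then have $r\ge\kappa^b$. We
call the first coordinate $x^1$ of a point its {\it height}. Any of the
coordinates $\pm x^i$ could be used instead.

We shall observe the particles \eqref{sde} in stages. At each stage we advance
one of them, or both by the same amount of time, up to a stopping time. The
{\it record} consists of the positions visited and of the values of $v$ and of
the layers at these positions. All stopping rules depend only on the record.
After finitely many stages, let $\cF$ be the $\sigma$-algebra generated by the
record, and reset both clocks to zero. By the strong Markov property for a fixed
field, the particles are now driven by two independent Brownian motions that are
independent of $\cF$ and of the field. Let $Z_t=X_t-Y_t$. Let $\cH_t$ be
generated by $\cF$ and the record of both particles on $[0,t]$, with
$\cH_t=\cF$ for $t<0$.

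\begin{definition}\label{adm}
Let $K,M\ge2$, and let $s>0$ be $\cF$-measurable. The configuration is
admissible at scale $s$ if
\begin{itemize}
\item[(i)] $\kappa\le s^{1+2\alpha}$, $|X_0|\le1/8$ and $|Z_0|\le Ks$;
\item[(ii)] all recorded positions lie in $\Omega$, the points $X_0,Y_0$ have the
same height, and no recorded position is higher;
\item[(iii)] $V=u(X_0)$ satisfies $V^1\ge1/M$, and $\E[e^N|\cF]\le M$.
\end{itemize}
\end{definition}

Note that (iii) implies $|V|\le C\E[N|\cF]\le C\log M$.

\begin{proposition}\label{diff}
There is $c=c(\alpha)>0$ such that the following holds when $s$ is small enough
in terms of $K,M$. Suppose that the configuration is admissible at scale $s$.
Put
\[
T=s^\gamma,\qquad \nu=\kappa s^{-1-2\alpha},\qquad
\cL=D_V(z):\nabla^2+2\nu\Delta .
\]
Let $\sigma\le T$ be an $\cH_t$-stopping time such that $|Z_t|\le Ks$ for
$t\le\sigma$. Then for every $f\in C^3_b(\R^d)$, which may depend on $\cF$,
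\[
\bigg|\E\bigg[f\Big(\frac{Z_\sigma}s\Big)-f\Big(\frac{Z_0}s\Big)
-\frac1T\int_0^\sigma\cL f\Big(\frac{Z_t}s\Big)\,dt\,\bigg|\,\cF\bigg]\bigg|
\le C(K,M)\,s^c\,\|f\|_{C^3}.
\]
\end{proposition}

For the rest of this section all expectations are conditional on $\cF$. The
proof requires some preparation. The first lemma expresses the fact that the
field above the particles has not yet been seen. Consider the record of $X$ up
to a time $t$ and of $Y$ up to a time $t'$, including everything recorded before
the reset. Let $L$ be the greatest height in it, with $L=\infty$ if a recorded
position lies outside $\Omega$. Call a random variable {\it $r$-known} if it is a
function of this record, the entire Brownian paths, $v$, and the layers other
than $w_r$.

\begin{lemma}\label{fresh}
Let $G\in L^2$ and the points $p,q$ be $r$-known. Suppose that $G=0$ unless
$p,q\in\Omega$ and $p^1>L+r$. If $\partial$ is the identity or a first order
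derivative, then
\[
\E[G\,w_r(p)]=0,\qquad
\E[G\,\partial w^i_r(p)\,w^j_r(q)]=\E[G\,\partial Q^{ij}_r(p-q)].
\]
\end{lemma}

\begin{proof}
We may multiply $G$ by any bounded $\cF$-measurable variable, so it suffices to
consider unconditional expectations. For $\lambda\in\mathbb Q$, let
$\cG_\lambda$ be generated by the Brownian paths, $v$, the other layers, and the
restriction of $w_r$ to $\Omega_\lambda=\Omega\cap\{x^1<\lambda\}$. Until a
trajectory leaves $\Omega_\lambda$, it is determined by its Brownian path and
the field in $\Omega_\lambda$. Hence $\{L<\lambda\}\in\cG_\lambda$, and on this
event all $r$-known variables are $\cG_\lambda$-measurable.

Enumerate the rationals and take the first $\lambda$ with $L<\lambda<p^1-r$. Each
value $\lambda$ is taken on an event in $\cG_\lambda$, and on that event we
condition on $\cG_\lambda$. The values of the Gaussian field $w_r$ in
$\Omega\cap\{x^1>\lambda+r\}$ are uncorrelated with its values in
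$\Omega_\lambda$. The conditioning therefore changes neither their mean nor
their covariance with the other values of $w_r$.
\end{proof}

Next we collect some pathwise estimates. Set
\[
\eta=\alpha^2/8,\qquad r_1=\max(s^3,\kappa^b),\qquad r_2=s^{1-\eta},\qquad
h_r=8KM(r+s),\qquad \tau=h_{r_2}.
\]
Since $b(1+2\alpha)>1$, each of the ratios $r_1/s$, $s/r_2$, $r_2/T$ is bounded
by a positive power of $s$. We write $a\lesssim a'$ if
$a\le C(K,M)s^{-C'\zeta}a'$ with an absolute constant $C'$. We write $o(1)$ for a
quantity bounded by $C(K,M)s^c$ with $c=c(\alpha)>0$. The number $\zeta$ is
chosen so small that the factors $s^{-C'\zeta}$ are absorbed by each of the
finitely many powers of $s$ gained below.

Let $\Gamma$ be the event that $N\le s^{-\zeta}$ and that the increments of both
new Brownian motions over every interval $[t,t+h]\subset[0,1]$ are at most
$s^{-\zeta}(h+s^3)^{1/2}$. Its complement has probability $O(s^p)$ for every
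$p$. All quantities below are bounded by polynomials in $1/s$, $N$ and the
suprema of these Brownian motions on $[0,1]$. Hence the complement of $\Gamma$
contributes $O(s^{10})$ to each expectation, and we shall ignore such terms. In
particular, Lemma~\ref{fresh} may be used whenever its geometric hypothesis
holds on $\Gamma$, since we can multiply $G$ by the indicator of that
hypothesis.

On $\Gamma$, with $g$ as in Lemma~\ref{N},
\begin{equation}\label{holder}
|\nabla^jw_r|\lesssim r^{\alpha-j}\ \ (r\ge r_1,\ j\le2),\qquad
\sum_{r<r_1}|w_r|\lesssim s^{3\alpha},\qquad
|g(x)-g(y)|\lesssim(|x-y|+s^3)^\alpha .
\end{equation}
Let $W$ be $X$ or $Y$, and consider times in $[0,s^{-\zeta}T]$. On $\Gamma$ the
particles move by $\lesssim T$, so they stay in $\Omega$, and
\begin{gather}
u(W_t)=V+o(1),\qquad W_{t+h}-W_t=hV+o(1)(h+r_1),\label{ballistic}\\
|W_{t+h}-W_t-h\,u(W_t)|\lesssim h^{1+\alpha}\quad\text{if }h\ge s,\label{euler}\\
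|Z_{t+h}-Z_t|\lesssim s^{1+\alpha-\eta}\quad\text{if }|Z_t|\le Ks
\text{ and }h\le\tau .\label{short}
\end{gather}
These follow by integrating \eqref{sde} and using \eqref{holder}. The Brownian
term is controlled by $\kappa/r_1\le\kappa^{1-b}$ in \eqref{ballistic}, and by
$\kappa\le s^{1+2\alpha}$ in the other two bounds. For \eqref{short}, note that
the relative velocity is $\lesssim s^\alpha$ as long as $|Z|\le2Ks$.

By \eqref{ballistic}, a particle gains height at least $h/(2M)$ in any time
$h\ge r_1$. Before time $\sigma$ the two heights differ by at most $Ks$. So on
$\Gamma$ we have:
\begin{equation}\label{height}
\begin{gathered}
\text{if $h\ge h_r$ and $0\le t-h<\sigma$, then $X_t$ and $Y_t$ are higher by at
least $4r+3Ks$}\\
\text{than every position recorded up to time $t-h$.}
\end{gathered}
\end{equation}

The next lemma shows that a single fine layer produces almost no drift. The term
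of order $r^{2\alpha}$ that one might expect vanishes by incompressibility.

\begin{lemma}\label{fine}
Let $r_1\le r\le r_2$ and $h_r\le h\le t\le s^{-\zeta}T$. Let $G$ be
$\cH_{t-h}$-measurable, with $|G|\le1$ and $G=0$ on $\{\sigma\le t-h\}$. Then
\[
|\E[G\,w_r(X_t)]|+|\E[G\,w_r(Y_t)]|\lesssim r^{2\alpha+\alpha^2}+s^{3\alpha}.
\]
\end{lemma}

\begin{proof}
It is enough to consider $X$. Let $t_0=t-8KMr$. On $[t_0,t]$, let $\tilde X$
solve the equation for $X$ with the same noise, with drift $u-w_r$, and with
$\tilde X_{t_0}=X_{t_0}$. Then
\[
\frac d{dt'}(X-\tilde X)=w_r(\tilde X)+u(X)-u(\tilde X).
\]
On $\Gamma$, boundedness of the drift gives $|X-\tilde X|\lesssim r$. Then
\eqref{holder} gives $|X-\tilde X|\lesssim r^{1+\alpha}$, and a second use of
\eqref{holder} gives
\[
\Big|X_t-\tilde X_t-\int_{t_0}^tw_r(\tilde X_{t'})\,dt'\Big|
\lesssim r\,(r^{1+\alpha}+s^3)^\alpha .
\]
By Taylor's formula,
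\[
\Big|w^i_r(X_t)-w^i_r(\tilde X_t)
-\int_{t_0}^t\partial_jw^i_r(\tilde X_t)\,w^j_r(\tilde X_{t'})\,dt'\Big|
\lesssim r^{2\alpha+\alpha^2}+s^{3\alpha}.
\]
Apply Lemma~\ref{fresh} to the record of $X$ up to $t_0$ and of $Y$ up to $t-h$.
Both $G$ and $\tilde X$ are $r$-known. On $\Gamma\cap\{G\ne0\}$ we have
$X^1_t\ge L+4r$, by \eqref{ballistic} and \eqref{height}, and so
$\tilde X_t^1>L+r$. Therefore $\E[Gw_r(\tilde X_t)]$ vanishes. So does the
expectation of $G$ times the integral, because $\partial_jQ_r^{ij}=0$.
\end{proof}

For layers much coarser than $s$, we must use the cancellation between the two
particles. This requires a bound on the increments of $Z$, which we prove at the
same time. Write $\delta g(t)=g(X_t)-g(Y_t)$, and set
\[
y_r(t)=\one_{\{t<\sigma\}}\,\delta w_r(t),\qquad
\omega(h)=\sup_{t\ge0,\ 0\le h'\le h}\E|Z_{(t+h')\wedge\sigma}-Z_{t\wedge\sigma}| .
\]
On $\Gamma$ we have $|y_r|\lesssim A_r:=\min(r^\alpha,sr^{\alpha-1})$ for
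$r\ge r_1$, and $h_rA_r\lesssim sr^\alpha$. Define
\[
\eps_r=\begin{cases}r^{2\alpha+\alpha^2}+s^{3\alpha},&r_1\le r\le r_2,\\
sr^{2\alpha-1}+r^{\alpha-1}\omega(h_r),&r_2<r\le T.\end{cases}
\]

\begin{lemma}\label{means}
For $r_1\le r\le T$ and every interval $I\subset[0,T]$,
\begin{equation}\label{condmean}
\int_I\E\big|\E[y_r(t)\,|\,\cH_{t-h_r}]\big|\,dt\lesssim|I|\,\eps_r+sr^\alpha .
\end{equation}
Moreover,
\begin{equation}\label{sumeps}
\sum_{r_1\le r\le T}\eps_r\lesssim s^{2\alpha+\eta\gamma/2}.
\end{equation}
\end{lemma}

\begin{proof}
The times $t<h_r$ contribute $\lesssim h_rA_r\lesssim sr^\alpha$ to
\eqref{condmean}. Let $t\ge h_r$ and $t_0=t-h_r$.

{\it Case I: $r\le r_2$.} Replace $y_r(t)$ by
$\one_{\{t_0<\sigma\}}\delta w_r(t)$. The two differ only for
$\sigma\le t<\sigma+h_r$, and there $|\delta w_r|\lesssim A_r$ by \eqref{short}.
The replacement thus costs $\lesssim sr^\alpha$, and Lemma~\ref{fine} gives
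\eqref{condmean}.

{\it Case II: $r>r_2$.} Put $p=X_{t_0}+h_ru(X_{t_0})$ and
\[
\hat y(t)=\one_{\{t_0<\sigma\}}\big[w_r(p)-w_r(p-Z_{t_0})\big].
\]
By \eqref{euler}, $|p-X_t|\lesssim r^{1+\alpha}=o(1)r$. By \eqref{height} and
Lemma~\ref{fresh}, $\hat y(t)$ has conditional mean zero given $\cH_{t_0}$. For
$t<\sigma$,
\[
|y_r(t)-\hat y(t)|\lesssim sr^{\alpha-2}|X_t-p|+r^{\alpha-1}|Z_t-Z_{t_0}|,
\]
which contributes $\lesssim|I|\eps_r$. For $t\ge\sigma$ the difference is
$\lesssim A_r$, and it vanishes unless $t<\sigma+h_r$. This proves
\eqref{condmean}.

To prove \eqref{sumeps}, let
\[
\Lambda=\max_{r_2<r\le T}\frac{\omega(h_r)}{(rs^{1+2\alpha})^{1/2}}<\infty .
\]
For $r>r_2$ we have
$\eps_r\le s^{2\alpha}[(s/r)^\gamma+\Lambda(s/r)^{\gamma/2}]$. Also
$r_2^{2\alpha+\alpha^2}+s^{3\alpha}\le2s^{2\alpha+6\eta}$. Hence
\begin{equation}\label{boot}
\sum_r\eps_r\lesssim s^{2\alpha+\eta\gamma/2}(1+\Lambda).
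\end{equation}
Fix a dyadic $\rho\in(r_2,T]$ and an interval $I$ of length at most $h_\rho$. The
increment of $Z_{t\wedge\sigma}$ over $I$ is the sum of the terms $\int_Iy_r$, a
similar term with $v$, and a Brownian term. The Brownian term has $L^2$ norm
$\lesssim(\rho s^{1+2\alpha})^{1/2}$. The field $v$ and the layers $r>\rho$
contribute $\lesssim s\rho^\alpha$, and the layers $r<r_1$ contribute
$\lesssim\rho s^{3\alpha}$.

For $r_1\le r\le\rho$, the variables $y_r(t)-\E[y_r(t)|\cH_{t-h_r}]$ are
orthogonal at times more than $h_r$ apart. Their integral over $I$ therefore has
$L^2$ norm $\lesssim(\rho h_r)^{1/2}A_r$. Since $0<\alpha<1/2$, the sum of these
bounds is dominated by $r\approx s$, and it is
$\lesssim(\rho s^{1+2\alpha})^{1/2}$. The conditional means are estimated by
\eqref{condmean}. As $s\rho^\alpha\le(\rho s^{1+2\alpha})^{1/2}$, we obtain
\[
\omega(h_\rho)\lesssim(\rho s^{1+2\alpha})^{1/2}+\rho\sum_r\eps_r .
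\]
Now $\rho s^{2\alpha}\le(\rho s^{1+2\alpha})^{1/2}$ because $\rho\le T$. So
\eqref{boot} gives $\Lambda\lesssim1+s^{\eta\gamma/2}\Lambda$. Hence
$\Lambda\lesssim1$, and \eqref{sumeps} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{diff}]
Assume that $\|f\|_{C^3}\le1$ and let $F(z)=f(z/s)$. By It\^o's formula,
\[
\E F(Z_\sigma)-F(Z_0)=\E\int_0^\sigma
\big[\nabla F(Z_t)\cdot\delta u(t)+2\kappa\Delta F(Z_t)\big]\,dt .
\]
The second term gives the term $2\nu\Delta$ in $\cL$. We split $\delta u$ into
layers. The field $v$ and the layers $r>T$ contribute $\lesssim T^\alpha$. The
layers $r<r_1$ contribute $\lesssim Ts^{-1}s^{3\alpha}=s^\alpha$.

If $r_2<r\le T$, replace $\nabla F(Z_t)$ by its value at time $\max(t-h_r,0)$.
This costs $\lesssim Ts^{-2}\omega(h_r)A_r\le Ts^{-1}\eps_r$. By
\eqref{condmean}, what remains is $\lesssim Ts^{-1}\eps_r+r^\alpha$. Since
$Ts^{-1}=s^{-2\alpha}$, \eqref{sumeps} shows that all these layers together
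contribute $o(1)$.

It remains to consider $w_*=\sum_{r_1\le r\le r_2}w_r$. By \eqref{holder} and
\eqref{short}, $|\delta w_*|\lesssim s^\alpha$ up to time $\sigma+\tau$.
Shifting the interval of integration by $\tau$ thus costs
$\lesssim\tau s^{\alpha-1}=o(1)$, and we are left with
\[
\E\int_0^\sigma\nabla F(Z_{t+\tau})\cdot\delta w_*(t+\tau)\,dt .
\]
Expand $\nabla F(Z_{t+\tau})$ about $Z_t$ to first order. By \eqref{short}, the
remainder contributes
$\lesssim Ts^{-3}s^{2+2\alpha-2\eta}s^\alpha=s^{\alpha-2\eta}$. By
Lemma~\ref{fine} with $h=\tau$, the term with $\nabla F(Z_t)$ contributes
$\lesssim Ts^{-1}s^{2\alpha+6\eta}=s^{6\eta}$. The remaining term is
\begin{equation}\label{second}
\int_0^T\E\Big[\one_{\{t<\sigma\}}\nabla^2F(Z_t):
(Z_{t+\tau}-Z_t)\otimes\delta w_*(t+\tau)\Big]\,dt .
\end{equation}

Here we replace the trajectories by straight lines. Fix $t<\sigma$, put
$V'=u(X_t)$, and for $0\le h\le\tau$ let
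\[
\bar X_h=X_t+hV',\qquad \bar Y_h=Y_t+hV',\qquad
\bar\delta g(h)=g(\bar X_h)-g(\bar Y_h).
\]
By \eqref{holder} and \eqref{euler}, these points are within
$\lesssim\tau^{1+\alpha}$ of $X_{t+h}$ and $Y_{t+h}$. So $\delta g(t+h)$ and
$\bar\delta g(h)$ differ by $\lesssim\tau^{\alpha+\alpha^2}$ for $g=u$ and
$g=w_*$, and both are $\lesssim s^\alpha$. Let $\beta$ be the Brownian part of
$Z_{t+\tau}-Z_t$, so that $|\beta|\lesssim\tau s^\alpha$. The tensor product in
\eqref{second} differs from
\begin{equation}\label{lines}
\Big(\beta+\int_0^\tau\bar\delta u(h)\,dh\Big)\otimes\bar\delta w_*(\tau)
\end{equation}
by $\lesssim s^\alpha\tau^{1+\alpha+\alpha^2}\lesssim s^{1+2\alpha+\alpha^2-2\eta}$.
Since $Ts^{-2}=s^{-1-2\alpha}$, this changes \eqref{second} by
$\lesssim s^{6\eta}$.

By \eqref{height}, the points $\bar X_\tau,\bar Y_\tau$ are higher by more than
$r_2$ than all positions recorded up to time $t$. We may therefore apply
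Lemma~\ref{fresh} to each layer $w_r$ in the second factor of \eqref{lines}. The
terms involving $\beta$, $v$ or a different layer vanish. Hence, inside the
expectation in \eqref{second}, the matrix \eqref{lines} may be replaced by
\[
\sum_{r_1\le r\le r_2}\int_0^\tau
\big[2Q_r(hV')-Q_r(Z_t+hV')-Q_r(Z_t-hV')\big]\,dh .
\]
The integrands vanish for $h>\tau$, by the choice of $\tau$. So this is the part
of the series \eqref{Ddef} for $D_{V'}(Z_t)$ with $r_1\le r\le r_2$. By
\eqref{Dterm}, the omitted part is at most
\[
Cs^{1+2\alpha}\big[(r_1/s)^{1+2\alpha}+(s/r_2)^\gamma\big]=o(1)s^{1+2\alpha}.
\]
Since $V'=V+o(1)$, Lemma~\ref{D} allows us to replace $V'$ by $V$ with an error
of the same size. Thus \eqref{second} equals
$\E\int_0^\sigma D_V(Z_t):\nabla^2F(Z_t)\,dt+o(1)$. The proposition now follows
from the homogeneity of $D_V$.
\end{proof}

\section{Separation of Trajectories}\label{separation}

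We return to the pair \eqref{sde} in the truncated field, started at the origin.
Now $V=u(0)$, and $Z_t=X_t-Y_t$ refers to the original clocks. Let $\cF_0$ be
generated by the values of $v$ and of the layers at the origin. We take as the
height the coordinate $\pm x^i$ in which $V$ is largest, and call it $x^1$. Let
\[
\mathcal A_M=\{V^1\ge2/M,\ \E[e^N|\cF_0]\le M\}.
\]
The vector $V$ is Gaussian, with covariance bounded below independently of
$\kappa$. Together with Lemma~\ref{N}, this shows that $\Pp(\mathcal A_M)\to1$
as $M\to\infty$, uniformly in $\kappa$. On $\mathcal A_M$ the initial
configuration is admissible at every scale $s\ge\ell$, where
\[
\ell=\kappa^{1/(1+2\alpha)}
\]
is the dissipative scale. In this section, $o(1)$ denotes a quantity that
vanishes when first $\kappa\to0$ and then $R\to0$.

The key estimate says that the time needed to reach a distance $R$ does not grow
as $\kappa\to0$.

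\begin{proposition}\label{escape}
For every $\eps>0$ there is $A$ such that
\[
\Pp\Big(\max_{t\le AR^\gamma}|P_VZ_t|<R/2\Big)\le\eps+o(1).
\]
\end{proposition}

\begin{proof}
Choose $M$ so that $\Pp(\mathcal A_M^c)+\E e^N/M\le\eps/2$, and work on
$\mathcal A_M$. We construct a sequence of configurations in which the two
particles have the same height, but in general different clocks. Denote the
$n$-th pair of positions by $X^{(n)},Y^{(n)}$ and the corresponding
$\sigma$-algebra by $\cF_n$. Put
\[
V_n=u(X^{(n)}),\qquad
s_n=\big(|P_{V_n}(X^{(n)}-Y^{(n)})|^2+\ell^2\big)^{1/2}.
\]
Thus $s_0=\ell$. Since the heights agree,
$|X^{(n)}-Y^{(n)}|\le s_n|V_n|/V_n^1$ when $V_n^1>0$. So we can fix $K=K(M)$ such
that $|X^{(n)}-Y^{(n)}|\le(K-1)s_n$ whenever condition (iii) of
Definition~\ref{adm} holds.

{\it One step.} Suppose that $s=s_n\le R$ and that the $n$-th configuration is
admissible at scale $s$. Reset the clocks, and in this step write $Z$ for the
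separation in the new clocks. Run both particles up to the time $\sigma$ at
which $|Z_t-Z_0|$ first equals $s/2$, or up to $T=s^\gamma$ if that is earlier.
Then run each particle by itself until it reaches the greatest height recorded
so far, but for a time at most $C_1s$, where $C_1=2M(K+1)$. This defines the next
configuration. We call the step successful if both particles reach that height,
all recorded positions lie in $\Omega$, and $s_{n+1}\le2s$. Otherwise we put
$s_{n+1}=0$ and stop.

Let $\lambda=\ell/s$ and $q(z)=(|P_{V_n}z|^2+\lambda^2)^{1/2}$, so that
$q(Z_0/s)=1$ and $\nu=\lambda^{1+2\alpha}$. On the event $\Gamma$ of
Section~\ref{approx}, \eqref{ballistic} shows that at time $\sigma$ both
particles are within $(K+o(1))s$ of the greatest height, and that they reach it
in the time allowed. In doing so they move parallel to $V_n$, up to an error
$o(1)s$. Also $V_{n+1}=V_n+o(1)$. Hence, on $\Gamma$, the step is successful and
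\begin{equation}\label{resync}
s_{n+1}=s\,\big(q(Z_\sigma/s)+o(1)\big).
\end{equation}

On the ball $|z-Z_0/s|\le1/2$ we have $1/2\le q\le3/2$. Write $q^\gamma=g(|y|)$
with $y=P_{V_n}z$. Then $g'/|y|=\gamma q^{\gamma-2}$ and
$g''\ge\gamma(\gamma-1)q^{\gamma-2}$. By \eqref{radial},
\[
\cL q^\gamma\ge\gamma q^{\gamma-2}\Big[b_2(d-2)(d-1)\frac{|y|^{1+2\alpha}}{|V_n|}
+2(d-3+\gamma)\lambda^{1+2\alpha}\Big]\ge c(M)>0
\]
on this ball. Extend $q^\gamma$ from the ball to a function with bounded $C^3$
norm. Proposition~\ref{diff} gives
\[
\E[q^\gamma(Z_\sigma/s)\,|\,\cF_n]\ge1+c(M)\,\E[\sigma/T\,|\,\cF_n]-o(1).
\]
The same proposition, applied to $|z-Z_0/s|^2$, gives
$\Pp(\sigma<T|\cF_n)\le C(M)\E[\sigma/T|\cF_n]+o(1)$. Therefore
$\E[\sigma/T|\cF_n]$ is bounded below by a positive constant. Combining this with
\eqref{resync}, we find $c_1=c_1(M)>0$ such that, for small $R$,
\begin{equation}\label{submart}
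\E[s_{n+1}^\gamma\,|\,\cF_n]\ge(1+c_1)\,s_n^\gamma .
\end{equation}

{\it Iteration.} Let $n_*$ be the first $n$ for which $s_n>R$, or the $n$-th
configuration is not admissible at scale $s_n$, or the preceding step has
failed. Since $s_n\le2R$ for $n\le n_*$, summing \eqref{submart} gives
\begin{equation}\label{total}
\E\sum_{n<n_*}s_n^\gamma\le(2R)^\gamma/c_1 .
\end{equation}
In particular $n_*<\infty$ almost surely, because $s_n\ge\ell$ for $n<n_*$. Step
$n$ fails with conditional probability at most $Cs_n^2$, so by \eqref{total} the
probability of any failure is $O(R^2)$. By Doob's inequality, the martingale
$\E[e^N|\cF_n]$ exceeds $M$ for some $n$ with probability at most $\E e^N/M$. By
\eqref{total}, we can choose $A$ so that
\[
\sum_{n<n_*}s_n^\gamma\le AR^\gamma/2
\]
outside an event of probability $\eps/2$. Exclude these three events, and also
the complement of the event $\Gamma$ for the initial configuration at scale $R$.
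Together with $\mathcal A_M^c$, we have excluded a probability of at most
$\eps+o(1)$.

Let $t_X,t_Y$ be the original clocks of the two particles in the configuration
$n_*$. Step $n$ takes time at most $2s_n^\gamma$, and it changes the difference
of the clocks by at most $C_1s_n$. Hence
\[
t_X,t_Y\le AR^\gamma,\qquad
|t_X-t_Y|\le C_1R^{1-\gamma}\sum_{n<n_*}s_n^\gamma\le C_1AR .
\]
By \eqref{ballistic} at scale $R$, we have $|X^{(n_*)}|\le1/8$ and
$V_{n_*}=V+o(1)$. So the final configuration is admissible, and we must have
stopped because $R<s_{n_*}\le2R$. Consequently
$|P_V(X_{t_X}-Y_{t_Y})|\ge(1-o(1))R$. By \eqref{ballistic} again,
$|P_V(Y_{t_Y}-Y_{t_X})|=o(1)R$. Thus $|P_VZ_{t_X}|\ge R/2$.
\end{proof}

Once the particles have separated, they do not come back together. Put
$z_t=Z_{tR^\gamma}/R$.

\begin{proposition}\label{window}
For every $\eps>0$ there is $K$ such that, with probability at least
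$1-\eps-o(1)$,
\begin{equation}\label{win}
|z_t|<K\ \text{ for }0\le t\le1,\qquad
|P_Vz_t|>1/K\ \text{ for }1/2\le t\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $M$ with $\Pp(\mathcal A_M^c)\le\eps/4$, and restrict all expectations to
$\mathcal A_M$. We apply Proposition~\ref{diff} to the initial configuration,
with $s=R$. Here $\nu\to0$ as $\kappa\to0$.

Let $\sigma$ be the first time $|z_t|=K_0$, or $1$ if that is earlier. The
function $f=(1+|z|^2)^{\gamma/2}$ satisfies $|\cL f|\le C(M)$ on all of $\R^d$.
Cutting it off outside the ball of radius $K_0$, we get
$K_0^\gamma\,\Pp(|z_\sigma|=K_0)\le C(M)+o(1)$. Fix $K_0$ so that this
probability is at most $\eps/4+o(1)$.

By Proposition~\ref{escape}, with $2R/K_1$ in place of $R$, we can fix $K_1$ so
that $|P_Vz_t|$ reaches $1/K_1$ before time $1/2$, except with probability
$\eps/4+o(1)$. Let $\sigma_1$ be the first time it does so, or $\sigma$ if that
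is earlier. For $K_2>K_1$, let $\sigma_2$ be the first time after $\sigma_1$ at
which $|P_Vz_t|=1/K_2$, or $\sigma$ if that is earlier.

Put $p=d-2+2\alpha$. By \eqref{radial}, the function $|P_Vz|^{-p}$ is
annihilated by $D_V:\nabla^2$. Choose $f\in C^3_b$ with $f\ge0$ that agrees with
it for $|P_Vz|\ge1/(2K_2)$. Subtracting the conclusions of
Proposition~\ref{diff} for $\sigma_2$ and $\sigma_1$ gives
$\E[f(z_{\sigma_2})-f(z_{\sigma_1})]=o(1)$. The difference vanishes unless
$\sigma_1<\sigma$, in which case $f(z_{\sigma_1})=K_1^p$. Hence
\[
\Pp\big(\sigma_1<\sigma,\ |P_Vz_{\sigma_2}|=1/K_2\big)\le(K_1/K_2)^p+o(1).
\]
Choose $K_2$ so that $(K_1/K_2)^p\le\eps/4$, and take $K=\max(K_0,K_2)$.
\end{proof}

\section{The Dissipation Theorems}\label{dissipation}

By Lemma~\ref{trunc}, deleting the finest layers changes $a_k^\kappa(t)$ by an
amount that tends to zero with $\kappa$. So Theorem~\ref{modes} may be proved for
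the truncated field. By \eqref{diag}, the numbers $a^\kappa_k(t)$ are the Fourier
coefficients of the law of $X_t-Y_t$ on the torus. The integral of a continuous
function against this law is therefore also unchanged in the limit $\kappa\to0$.

\begin{proof}[Proof of Theorem~\ref{pairs}]
For the truncated field, use Proposition~\ref{window} with $R=t^{1/\gamma}$, at
the rescaled time $1$. To pass to the full field, use a continuous function of
the distance that equals $1$ on $[R/K,KR]$ and vanishes outside $[R/(2K),2KR]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nonunique}]
Let $E_t$ be the event that the solution starting at $0$ is unique on $[0,t]$. On
$E_t$, both $X$ and $Y$ converge to this solution as $\kappa\to0$, by the
Arzel\`a--Ascoli theorem. So Theorem~\ref{pairs} gives $\Pp(E_t)\to0$ as
$t\to0$. Every solution can be continued, so $E_t\subset E_{t'}$ for $t'<t$.
Hence $\Pp(E_t)=0$ for all $t$. Stationarity and Fubini's theorem finish the
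proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modes}]
Given $\eps$, take $K$ from Proposition~\ref{window} and $M$ with
$\Pp(\mathcal A_M^c)\le\eps$. Let $R=m/|k|$ with $m>0$ fixed, and let
$\hat k=k/|k|$. By \eqref{diag},
\[
a^\kappa_k(tR^\gamma)=\E\cos(m\hat k\cdot z_t).
\]
Below, $o(1)$ refers to the limit $\kappa\to0$ followed by $|k|\to\infty$. If
$m\le\eps/K$, then \eqref{win} gives $a_k^\kappa(R^\gamma)\ge1-3\eps-o(1)$. This
proves the first bound.

For the second bound we take $m$ large. Let $0\le\chi\le1$ be a smooth function
that equals $1$ on $\{|z|\le K,\ |P_Vz|\ge1/K\}$ and is supported in
$\{|z|<2K,\ |P_Vz|>1/(2K)\}$. On $\mathcal A_M$ put
\[
f(z)=-\frac{\chi(z)\cos(m\hat k\cdot z)}{m^2\;\hat k\cdot D_V(z)\hat k}.
\]
By Lemma~\ref{D}, this function is smooth, $|f|\le C/m^2$, and
\[
|D_V:\nabla^2f-\chi\cos(m\hat k\cdot z)|\le C/m ,
\]
with $C=C(K,M)$. Let $\sigma$ be the first time $|z_t|=K$, or $1$ if that is
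earlier. Proposition~\ref{diff} for $\sigma$ and for $\sigma\wedge\frac12$ yields
\[
\bigg|\E\bigg[\one_{\mathcal A_M}\int_{\sigma\wedge\frac12}^{\sigma}
\chi(z_t)\cos(m\hat k\cdot z_t)\,dt\bigg]\bigg|\le\frac Cm+o(1).
\]
On the event \eqref{win}, the integral equals
$\int_{1/2}^1\cos(m\hat k\cdot z_t)\,dt$. Since $a^\kappa_k$ is non-increasing,
\[
\frac12a_k^\kappa(R^\gamma)\le\int_{1/2}^1a_k^\kappa(tR^\gamma)\,dt
\le2\eps+\frac Cm+o(1).
\]
Choose $m\ge C/\eps$ and recall that $R^\gamma=m^\gamma|k|^{-\gamma}$. As $\eps$
is arbitrary, the theorem follows.
\end{proof}

It remains to pass from high modes to an arbitrary datum. The idea is that a
datum which is not dissipated would produce, by stationarity, a rapidly
oscillating function which is not dissipated either.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $t>0$, write $\cD^\kappa=\cD^\kappa_t$, and let
$\bar a_k=\limsup_{\kappa\to0}a^\kappa_k(t)$. By Theorem~\ref{modes} and
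monotonicity in time, $\bar a_k\to0$ as $|k|\to\infty$. By \eqref{diag} and
Fatou's lemma, for every $\theta\in L^2$,
\begin{equation}\label{limsup}
\limsup_{\kappa\to0}\E\|S^\kappa_t\theta\|^2\le\sum_k\bar a_k|\hat\theta(k)|^2 .
\end{equation}

We prove (ii) first. Suppose that \eqref{inprob} fails. Then there are $p>0$,
$\kappa_j\to0$ and $\eps_j\to0$ such that
$\Pp(\cD^{\kappa_j}(\phi_0)\le\eps_j)\ge p$. By \eqref{fdr}, $(\cD^\kappa)^{1/2}$
is a seminorm bounded by the $L^2$ norm, and
$\cD^\kappa(\Phi\circ\phi_0)\le\Lip(\Phi)^2\,\cD^\kappa(\phi_0)$ for Lipschitz
$\Phi$. Since $\phi_0$ is not constant, the preimage $E$ under $\phi_0$ of some
open set has measure strictly between $0$ and $1$. Its indicator is an $L^2$
limit of functions $\Phi\circ\phi_0$. Hence there are numbers $\eps_j'\to0$ such
that
\begin{equation}\label{sets}
\Pp\big(\cD^{\kappa_j}(\one_{E+y})\le\eps_j'\big)\ge p
\end{equation}
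for $y=0$. By stationarity, \eqref{sets} holds for every $y\in\T^d$.

Fix an integer $n\ge2/p$. The translations that preserve $E$ up to a null set
form a proper closed subgroup of $\T^d$, which has measure zero. So there are
arbitrarily small $y$ for which the sets $E+iy$, $1\le i\le n$, are distinct
modulo null sets. Consider the finitely many functions
\[
\theta=\frac{\one_{E+iy}-\one_{E+i'y}}{\|\one_{E+iy}-\one_{E+i'y}\|},
\qquad 1\le i<i'\le n .
\]
They have norm one. The measure of $\{\theta\ne0\}$ tends to zero with $y$, and
so does $\sup_k|\hat\theta(k)|$. Since $\bar a_k\to0$, we can fix $y$ so that the
right side of \eqref{limsup} is at most $p^2/4$ for each of these functions.

On the other hand, among $n\ge2/p$ events of probability at least $p$, some two
have an intersection of probability at least $p^2/2$. This follows from the
Cauchy--Schwarz inequality for the sum of their indicators. Apply this to the
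events \eqref{sets} for the translations $iy$, and pass to a subsequence along
which the pair $i,i'$ is the same. For the corresponding $\theta$ we have
$\cD^{\kappa_j}(\theta)\le C\eps'_j$ with probability at least $p^2/2$. Thus
$\limsup_j\E\|S_t^{\kappa_j}\theta\|^2\ge p^2/2$, a contradiction. This proves
\eqref{inprob}.

For any sequence $\kappa_j\to0$,
\[
\Pp\Big(\limsup_j\cD^{\kappa_j}(\phi_0)\ge\eps\Big)
\ge\limsup_j\Pp\big(\cD^{\kappa_j}(\phi_0)\ge\eps\big),
\]
and the right side tends to $1$ as $\eps\to0$. Applying this to all rational
$t>0$ and using monotonicity in $t$, we see that $\phi_0$ is almost surely
dissipated anomalously.

Finally, \eqref{inprob} for $\phi_0=e_k$ shows that $\bar a_k<1$ for every
$k\ne0$. As $\bar a_k\to0$, we get $c=1-\sup_{k\ne0}\bar a_k>0$. Now (i) follows
from \eqref{limsup} with $\theta=\phi_0-\overline\phi$.
\end{proof}

\end{document}
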